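\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ex}{Ex}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
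\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Extracting non-canonical places of $F$-pure pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,B)$ be a sharply $F$-pure pair, of any dimension and any positive characteristic.
We show that every finite set of exceptional divisorial valuations with log discrepancy in $[0,1)$ is the set of exceptional divisors of a projective birational morphism, and that these divisors can be made $\qq$-Cartier.
On the closed interval $[0,1]$, the Rees algebra of the valuations is finitely generated if and only if it is so at the generic points of the centers of $F$-purity.
We give an application to degenerations of $F$-pure singularities.
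\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is about extracting a prescribed set of divisors in positive characteristic.
In characteristic zero, Moraga proved that any finite set of divisors with log discrepancy in $[0,1)$ can be extracted from a log canonical pair~\cite[Theorem 1]{Mor20}.
The klt case is~\cite[Corollary 1.4.3]{BCHM10}, and Liu and Xie treated generalized pairs~\cite{LX23}.
These proofs start from a log resolution and run a minimal model program. In the log canonical case they rely on the good minimal models of~\cite{Bir12,HX13}.
In positive characteristic, the minimal model program has been developed for threefolds~\cite{HX15,HNT20,HW22} and, assuming resolution of singularities, in part for fourfolds~\cite{HW23}.

We prove the extraction theorem in every dimension and every positive characteristic for sharply $F$-pure pairs, the Frobenius counterpart of log canonical pairs.
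The proof uses neither resolution of singularities nor the minimal model program.
Throughout, $k$ is an algebraically closed field of characteristic $p>0$.

\begin{introthm}\label{thm:extraction}
Let $(X,B)$ be a sharply $F$-pure pair over $k$, and let $\cV$ be a finite set of exceptional divisorial valuations with log discrepancy in $[0,1)$.
Then there is a projective birational morphism $\pi\colon Y\to X$ from a normal variety such that:
\begin{enumerate}
\item $\Ex(\pi)$ has pure codimension one,
\item each of its components is $\qq$-Cartier,
\item the valuations of these components are exactly the elements of $\cV$, and
\item $-G$ is ample over $X$ for some effective divisor $G$ with support $\Ex(\pi)$.
\end{enumerate}
Moreover, there is a boundary $B_Y$ on $Y$ such that:
\begin{enumerate}
\setcounter{enumi}{4}
\item $\pi_*B_Y=B$,
\item $(Y,B_Y)$ is sharply $F$-pure, hence log canonical,
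\item $K_Y+B_Y$ is ample over $X$, and
\item $\Ex(\pi)$ contains no log canonical center of $(Y,B_Y)$.
\end{enumerate}
\end{introthm}

The statement fails at log discrepancy one (Example~\ref{ex:endpoint}). The next theorem locates the obstruction.
For $\cV=\{v_1,\dots,v_s\}$ and $\mathbf m\in\nn^s$, let $\fa_{\mathbf m}\subset\cO_X$ be the ideal sheaf given by the conditions $v_i(f)\geq m_i$. The \emph{Rees algebra} of $\cV$ is
\[
\cR(\cV):=\bigoplus_{\mathbf m\in\nn^s}\fa_{\mathbf m}z^{\mathbf m}\subset\cO_X[z_1,\dots,z_s].
\]

\begin{introthm}\label{thm:rees}
Let $(X,B)$ be a sharply $F$-pure pair over $k$, and let $\cV$ be a finite set of exceptional divisorial valuations with log discrepancy in $[0,1]$.
Let $\cV_1\subset\cV$ consist of those with log discrepancy one.
Then $\cR(\cV)$ is finitely generated if and only if $\cR(\cV_1)$ is finitely generated at the generic point of every center of $F$-purity of $(X,B)$.
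In particular, $\cR(\cV)$ is finitely generated when $\cV_1$ is empty.
\end{introthm}

The condition is automatic if no valuation of $\cV_1$ has a center containing a center of $F$-purity.
So the following statement contains the analog of~\cite[Corollary 1]{Mor20}. For a single valuation it is optimal.

\begin{introcor}\label{cor:closed}
If the condition of Theorem~\ref{thm:rees} holds, then there is a morphism $Y\to X$ satisfying $(1)$--$(4)$ of Theorem~\ref{thm:extraction}.
If $\cV$ has one element, the converse holds as well.
\end{introcor}

When $\cV$ has several elements the extraction need not be unique. Finite generation controls the possible choices.

\begin{introcor}\label{cor:finite}
In the setting of Theorem~\ref{thm:extraction}, there are only finitely many models $Y\to X$ satisfying $(1)$--$(4)$, up to isomorphism over $X$.
\end{introcor}

We also obtain a version of the degeneration to a cone in~\cite[Theorem 2]{Mor20}.

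\begin{introcor}\label{cor:cone}
Let $(X,B)$ be a sharply $F$-pure pair with $X=\Spec R$ of dimension at least two. Let $v$ be a log canonical place centered at a closed point.
Then $\gr_vR$ is a finitely generated $F$-pure domain, and $X$ degenerates to the cone $\Spec\gr_vR$.
The base of this cone is the exceptional divisor of the extraction of $v$, and it is globally $F$-split.
\end{introcor}

All these results come from one algebraic statement. It takes the place of the existence of log canonical closures~\cite{HX13}.

\begin{introthm}\label{thm:algebra}
Let $S=\bigoplus_{m\geq0}S_m$ be a graded Krull domain over $k$, let $t\in S_0$, and let $q>1$ be a power of $p$. Assume that:
\begin{enumerate}
\item there are a finitely generated graded subalgebra $S'\ni t$ and an integer $\beta\geq1$ with $t^{\beta m}S_m\subset S'$ for all $m\geq0$, and
\item there is a graded $q^{-1}$-linear map $\psi\colon S\to S$ with $\psi(t)=1$.
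\end{enumerate}
Then $S$ is finitely generated.
\end{introthm}

The proof has two parts.
First, a determinant argument reduces finite generation to an estimate for valuations close to the compatibly split subvarieties (Proposition~\ref{prop:criterion}).
Second, we prove this estimate by showing that the jets of $S_m$ along these subvarieties have poles of order $o(m)$ at $t=0$ (Proposition~\ref{prop:jets}).

Sharply $F$-pure pairs are log canonical, but the converse is false.
We do not prove Theorem~\ref{thm:extraction} for all log canonical pairs in characteristic $p$, as the argument needs a Frobenius splitting.

\section{Preliminaries}

\begin{definition}
A \emph{pair} $(X,B)$ consists of a normal quasi-projective variety $X$ and an effective $\qq$-divisor $B$ such that $K_X+B$ is $\qq$-Cartier.
Divisorial valuations have value group $\zz$, and $a_v(X,B)$ denotes the log discrepancy.
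We call $v$ \emph{exceptional} if its center has codimension at least two, and a \emph{log canonical place} if $a_v(X,B)=0$.
\end{definition}

\begin{definition}
Let $q>1$ be a power of $p$, and write $F$ for the $q$-th power map.
An additive map $\psi$ is \emph{$q^{-1}$-linear} if $\psi(a^qf)=a\psi(f)$.
On a graded ring, it is \emph{graded} if it sends degree $m$ to degree $m/q$, and to zero when $q\nmid m$.
A \emph{splitting} of a ring $A$ is a $q^{-1}$-linear map $\phi\colon A\to A$ with $\phi(1)=1$.
An ideal $I$ is \emph{compatible} if $\phi(I)\subset I$.
\end{definition}

Such maps extend uniquely to localizations. We extend them to polynomial rings by $\psi(fz^m)=\psi(f)z^{m/q}$ if $q\mid m$, and by zero otherwise.

Compatible ideals are radical, and their minimal primes are compatible.
If $A$ is a finitely generated domain, there are finitely many of them~\cite{KM09,Sch09}. In particular, they are homogeneous when $\phi$ is graded.
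We denote by $\tau$ the smallest nonzero compatible ideal, which may be $A$.
For $0\neq J\in\tau$ the ideals $\phi^e(JA)$ increase with $e$, so they equal $\tau$ for $e\gg0$.
Also, $\phi$ preserves the normalization $A^\nu$. Indeed, the conductor $\fc$ is compatible, and $\fc\,\phi(f)\subset\phi(\fc)\subset\fc$ for $f\in A^\nu$.

On a normal variety, a nonzero $q^{-1}$-linear map $\psi$ determines an effective $\qq$-divisor $\Delta_\psi$ with $(q-1)(K_X+\Delta_\psi)\sim0$.
On a birational model, the divisor of $\psi$ is the log pull-back of $\Delta_\psi$, and $\psi$ preserves the structure sheaf if this divisor is effective~\cite[\S4 and \S7]{BS13}.
Hence, for a divisorial valuation $v$ and $m\in\zz$,
\begin{equation}\label{eq:disc}
v(f)\geq qm-(q-1)\bigl(1-a_v(X,\Delta_\psi)\bigr)\quad\Longrightarrow\quad v(\psi(f))\geq m.
\end{equation}
Here $(q-1)a_v(X,\Delta_\psi)$ is an integer.

\begin{definition}
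A pair $(X,B)$ is \emph{sharply $F$-pure} if $X$ is covered by affine open sets carrying a splitting $\phi$ with $\Delta_\phi\geq B$.
Such pairs are log canonical~\cite{HW02}.
A \emph{center of $F$-purity} is a subvariety whose ideal, at its generic point, is preserved by all the maps $\psi$ with $\Delta_\psi\geq B$~\cite{Sch10}.
\end{definition}

We collect the results from commutative algebra that we need.

\begin{theorem}\label{thm:known}
Let $T$ be a domain essentially of finite type over $k$.
\begin{enumerate}
\item {\rm(Huneke~\cite[Theorem 4.12]{Hun92})} For $0\neq J\in T$ there is $C$ such that $(\fb^n:J)\subset\fb^{n-C}$ for all ideals $\fb$ and all $n\geq C$.
\item {\rm(Rees, see~\cite[Theorem 9.1.2]{HS06})} If $T$ is local and $\fb$ is fixed, then $\overline{\fb^n}\subset\fb^{n-O(1)}$.
\item {\rm(\cite{Sch85})} If $T$ is normal, every power of a prime ideal contains a symbolic power of it.
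\item {\rm(Chevalley~\cite{Che43})} In a complete Noetherian local ring $(\Lambda,\fm)$, let $\fd_n$ be a decreasing sequence of ideals with intersection $\fd$. For each $i$, we have $\fd_n\subset\fd+\fm^i$ for $n\gg0$.
\item {\rm(Radu, Andr\'e~\cite{Rad92,And93})} A homomorphism of Noetherian $\mathbb F_p$-algebras whose relative Frobenius is flat is regular.
\end{enumerate}
\end{theorem}

Finally, if an ideal $\fg$ has $r$ generators, the pigeonhole principle gives
\begin{equation}\label{eq:pigeon}
\fg^{(l+r-1)q^e}\subset(\fg^l)^{[q^e]}.
\end{equation}

\section{Proof of the finite generation Theorem}

The proof of Theorem~\ref{thm:algebra} is inductive. We work with a class of algebras that is closed under restriction to compatible primes.

\begin{definition}
An \emph{admissible algebra} is a graded domain $S=\bigoplus_{m\geq0}S_m$ over $k$, with an element $0\neq t\in S_0$ and a graded splitting $\phi$ of $A:=S[1/t]$, such that $\phi(t^{-1}S)\subset S$ and condition (1) of Theorem~\ref{thm:algebra} holds.
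We call $S'$ a \emph{model} of $S$.

A \emph{semivaluation} on a ring is a map $w$ to $[0,\infty]$ with $w(fg)=w(f)+w(g)$, $w(f+g)\geq\min\{w(f),w(g)\}$, $w(0)=\infty$ and $w(k^*)=0$.
We always assume that $w(t)<\infty$, so that $w$ extends after inverting $t$.
It is a \emph{valuation} if it is finite on nonzero elements. Its value on a subset is the infimum of its values.
A semivaluation on $S$ is \emph{extremal} if $\inf_{m>0}w(S_m)/m=0$.
\end{definition}

Any larger finitely generated graded subalgebra of $S$ is again a model.
The ring $A=S'[1/t]$ is finitely generated, and each $S_m$ is a finite module over $S_0=S'_0$.
Iterating the condition on $\phi$ gives
\begin{equation}\label{eq:gain}
\phi^e(t^{-j}S)\subset S\qquad\text{for }j\leq q^{e-1}.
\end{equation}
From now on $S$ is admissible. We write $I_N=\bigoplus_{m\geq N}S_m$. If $I_1=0$ then $S$ is finitely generated, so we assume $I_1\neq0$ up to Proposition~\ref{prop:criterion}.

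\begin{lemma}\label{lem:J}
There are a homogeneous element $0\neq J\in\tau\cap tS$ and a model $S'\ni J$ with the following property.
For every $e$ there are finitely many homogeneous $a_i,b_i\in S'$, with $\deg b_i\leq q^e\deg J$, such that
\begin{equation}\label{eq:J}
J^{q^e}f=\sum_ia_i\,\phi^e(b_if)^{q^e}\qquad\text{for all }f\in A.
\end{equation}
\end{lemma}

\begin{proof}
Let $K=\Frac A$. The $K^q$-bilinear form $\phi(ab)^q$ on $K$ is nondegenerate.
Choosing dual bases and clearing denominators, we get an identity $Jf=\sum a_i\phi(b_if)^q$ with $J\neq 0$ and $J,a_i,b_i\in S$.
Passing to a homogeneous component of this identity of operators, we may assume that these elements are homogeneous, with $\deg a_i+\deg b_i=\deg J$.
Multiply it by a nonzero homogeneous element of $\tau\cap tS$, and choose $S'$ containing $J$, the $a_i$ and the $b_i$.
Iterating gives an identity for $J^{1+q+\dots+q^{e-1}}f$, and multiplying by a power of $J$ gives~\eqref{eq:J}.
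\end{proof}

We fix $J$, and only use models containing this one.
Put $D=\deg J+1$, and let $\fs_m\subset S$ be the ideal generated by $S_m,\dots,S_{m+D}$.
The first part of the next lemma is a form of the uniform approximation of graded systems of ideals in~\cite{ELS03}.

\begin{lemma}\label{lem:uniform}
\leavevmode
\begin{enumerate}
\item If $w$ is extremal, then $w(\fs_m)\leq w(J)$ for all $m\geq 1$.
\item Let $\cO$ be a localization of a model. There is a constant $C$ with the following property.
Let $\fb\subset\cO$ be an ideal, and suppose that $t^aS_n\subset\fb^l$ for $m\leq n\leq m+D$, where $m\geq1$, $l>C$ and $a\geq\beta(m+1)$. Then
\[
a\,w(t)+m\,\frac{w(f)}{\deg f}\geq(l-C)\,w(\fb)
\]
for every semivaluation $w$ on $\cO$ and every nonzero homogeneous $f\in I_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f\in I_1$ be homogeneous and $n=\lceil q^em/\deg f\rceil$. Apply~\eqref{eq:J} to $f^n$.
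For $e\gg0$, the elements $\phi^e(b_if^n)$ lie in $S_m+\dots+S_{m+D}$.
Thus $q^ew(J)+nw(f)\geq q^ew(\fs_m)$. Letting $e\to\infty$ and taking the infimum over $f$ proves (1).

In case (2), the element $t^{aq^e}f^n$ lies in $\cO$, and its product with $J^{q^e}$ lies in $\fb^{lq^e}$.
Applying Theorem~\ref{thm:known}(1) $q^e$ times, we get $t^{aq^e}f^n\in\fb^{(l-C)q^e}$. Now let $e\to\infty$.
\end{proof}

Put $r=\dim A+1$. The next lemma adapts the proof of the Brian\c con--Skoda theorem by Hochster and Huneke~\cite{HH90}.

\begin{lemma}\label{lem:skoda}
Let $0\neq c\in S$ be homogeneous and $\gamma>0$.
Let $\fj\subset S$ be generated by finitely many homogeneous elements of degree at least $\gamma\deg c$.
Assume that $w(\fj)\leq\gamma w(c)$ for every extremal valuation $w$.
Then $\fj$ has a reduction $\fg=(g_1,\dots,g_r)$ such that, for all integers $l\geq1$ and $b\geq\gamma(l+r)$,
\[
c^bI_N\subset\fg^l\qquad\text{for }N\gg0.
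\]
\end{lemma}

\begin{proof}
Take a model containing $c$ and the generators of $\fj$.
Then $r$ general linear combinations $g_i$ of the generators have no common zero on the blow-up, so they generate a reduction.
Let $M\geq 1$ bound the degrees of the generators. Let $f\in S_m$ with $m\geq(l+r)M$, and add $f$ to the model.

Let $u$ be a discrete valuation on the model, and put $d=\inf_{n>0}u(S_n)/n\geq-\beta u(t)$.
The formula $w(\sum f_n)=\min_n(u(f_n)-dn)$ defines an extremal valuation.
If $d\leq0$, the assumptions give $u(\fj)\leq\gamma u(c)$.
If $d>0$, they give $u(\fj)\leq\gamma u(c)+Md$, while $u(f)\geq md$.
In both cases $u(c^bf)\geq(l+r)u(\fj)$. So $c^bf$ is integral over $\fg^{l+r}$.
By~\eqref{eq:pigeon}, for $e\gg0$ we have
\[
(c^bf)^{q^e}\in\fg^{(l+r)q^e-O(1)}\subset(\fg^l)^{[q^e]}.
\]
Applying $\phi^e$ gives $c^bf\in\fg^l$.
\end{proof}

\begin{proposition}\label{prop:criterion}
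Let $S$ be admissible, and let $\fe\subset I_1$ and $\fc\subset S\cap\tau$ be finitely generated homogeneous ideals.
Assume that for every $\eta>0$ there is $j$ such that every extremal valuation $w$ satisfies
\begin{equation}\label{eq:dich}
w(\fe)\leq\eta\,w(t)\qquad\text{or}\qquad w(\fc)\leq j\,w(t).
\end{equation}
Then $S$ is finitely generated.
\end{proposition}

\begin{proof}
Choose $e_1\geq1$ with $\phi^{e_1}(JA)=\tau$.
The ideal of $S$ generated by $\phi^{e_1}(JS')$ is finitely generated and homogeneous. It contains $J$, and it contains $t^n\fc$ for some $n$.
So we may assume that $\fc$ is this ideal.

In Steps 1--3 we fix an extremal semivaluation $w$ with $w(J)<\infty$, and we prove that $w(I_1)=0$.

\smallskip
\noindent\emph{Step 1: a descending chain of lattices.}
Let $\kappa$ be the fraction field of $S/\{w=\infty\}$.
For $e\geq1$, consider the finite $\kappa$-algebra $V_e=F^e_*A\otimes_A\kappa$, and write $[f]$ for the class of $f\in A$.
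We have $[f]^{q^e}=f\cdot1$, so $[f]$ is a unit when $w(f)<\infty$.
For $\xi\in V_e$ define
\[
\nu_N(\xi)=\sup\Bigl\{\min_iw(u_i)\ :\ \xi=\sum u_i[f_i],\ u_i\in\kappa,\ f_i\in I_N\Bigr\},
\qquad\nu=\inf_N\nu_N.
\]
The functions $\nu_N$ are ultrametric, they decrease with $N$, and $\nu_N(\xi\xi')\geq\nu_N(\xi)+\nu_0(\xi')$.

We claim that for every $\delta>0$ and all $N\gg0$,
\begin{equation}\label{eq:stab}
\nu([f])>-\delta\qquad\text{for all }f\in I_N.
\end{equation}
Fix a basis $[h_1],\dots,[h_n]$ of $V_e$ with $h_i\in S$.
Let $d_N$ be the infimum of $w(\det([f_1],\dots,[f_n]))$ over all $f_i\in I_N$. This sequence is non-decreasing.
It is bounded below, because $J\cdot[f]=\sum\phi^e(b_if)[a_i]$ by~\eqref{eq:J}.
It is bounded above by $nw(J)$, because we can take $f_i=g^{q^e}h_i$ with $g\in\fs_N$ and $w(g)\leq w(J)$.
So it converges.
For $f\in I_N$ and $N'\geq N$, Cramer's rule gives $\nu_{N'}([f])\geq d_N-d_{N'}$. This proves~\eqref{eq:stab}.

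We will use the determinant trick in the following form.
Let $c,g_1,\dots,g_n\in S$, with $w(g_i)<\infty$ for some $i$, and let $\delta>0$. Then
\begin{equation}\label{eq:det}
[cg_i]=\sum_lh_{il}[g_l]\ \text{ for all $i$, with }\nu_N(h_{il})\geq-\delta
\quad\Longrightarrow\quad\nu_N([c^n])\geq-n\delta.
\end{equation}
Indeed, $\det([c]\,\mathrm{Id}-(h_{il}))$ kills a unit, so it is zero.

\smallskip
\noindent\emph{Step 2: we have $\nu([c])\geq0$ for all $c\in\fc$ and all $e$.}
Fix $e$ and $\delta$, and take $N\geq\deg J$ satisfying~\eqref{eq:stab}.
By Lemmas~\ref{lem:uniform}(1) and~\ref{lem:skoda}, the ideal $\fs_N$ has a reduction $\fg=(g_1,\dots,g_r)$ with $J^{r+2}I_{N'}\subset\fg^2\subset\fg I_N$ for some $N'$.
Note that $w(\fg)=w(\fs_N)<\infty$.
Since $\nu_{N'}([g_i])>-\delta$, the hypothesis of~\eqref{eq:det} holds for $c=J^{r+2}$.
As $\delta$ is arbitrary and $N$ is arbitrarily large, $\nu([J^{r(r+2)}])\geq0$.

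The elements $c\in S$ such that $\nu([c])\geq0$ for every $e$ form an ideal.
This ideal is stable under $\phi$, because $\phi$ induces a $\kappa$-linear map $V_{e+1}\to V_e$ and $\phi(I_{qN})\subset I_N$.
It contains a power of $J$. Hence it contains $J$, and therefore $\fc$.

\smallskip
\noindent\emph{Step 3: we have $w(I_1)=0$.}
Assume that $w(I_1)>0$.
Choose $n$ such that $\fe$ has $n$ generators and $\fc=(c_1,\dots,c_n)$ with $c_1=J$.
Choose an integer $\theta>n$ with $(\theta-n)w(I_1)\geq w(J)$, and then $\eta>0$ with $n(r+2)\theta\eta<1/q$.
Let $j$ be given by~\eqref{eq:dich}.
Take $e$ so large that $\gamma:=\eta\theta q^e\geq j$, and that $b:=\lceil\gamma(r+2)\rceil$ satisfies $nb\leq q^{e-1}$.

By~\eqref{eq:dich}, Lemma~\ref{lem:skoda} applies to $\fj=\fc+\fe^{\theta q^e}$ and $c=t$. It gives
\[
t^bI_N\subset\fc^2+\fe^{\theta q^e}\qquad\text{for }N\gg0.
\]
Every element $h$ of the right-hand side satisfies $[h]=\sum h_l[c_l]$ with $\nu(h_l)\geq0$.
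For $h\in\fc^2$ this is Step 2.
For $h\in\fe^{\theta q^e}$ we have $\nu_0([h])\geq w(J)$ by~\eqref{eq:pigeon}. So by Step 2 we can take $h_1=J^{-1}[J^{q^e-1}h]$ and the other $h_l$ zero.

Since $\nu_N([c_i])\geq0$, it follows that for every $\delta>0$ we can write $[t^bc_i]=\sum h_{il}[c_l]$ with $\nu(h_{il})\geq-\delta$.
By~\eqref{eq:det}, $\nu([t^{nb}])\geq0$.
Thus $[t^{nb}]=\sum u_i[f_i]$ with $f_i\in I_{q^e}$ and $w(u_i)>-w(I_1)$.
Apply the linear form on $V_e$ induced by $\phi^e(t^{-nb}\,\cdot\,)$.
By~\eqref{eq:gain}, we obtain $1=\sum u_if_i'$ in $\kappa$ with $f'_i\in I_1$. The right-hand side has positive value, a contradiction.

\smallskip
\noindent\emph{Step 4: uniformity.}
Let $\fj_M$ be the ideal generated by $S_1,\dots,S_M$.
We claim that for every $\eta>0$ and $M\gg0$, all extremal valuations satisfy
\begin{equation}\label{eq:small}
w(\fj_M)\leq\eta\,w(J).
\end{equation}
Suppose that $S'$ is generated in degrees at most $M_0\geq 1$.
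From $t^{\beta m}S_m\subset S'$ and extremality we get $w(\fj_{M_0})\leq\beta M_0w(t)$.
So~\eqref{eq:small} holds if $w(J)\geq Lw(t)$, where $L=\beta M_0/\eta$.

The remaining valuations can be rescaled to lie in the set of semivaluations with $w(t)=1$ and $w(\fs_m)\leq w(J)\leq L$ for all $m$.
This set is compact for pointwise convergence, and its elements are extremal.
By Step 3, it is covered by the increasing open sets $\{w(\fj_M)<\eta\}$.
As $w(J)\geq w(t)$, the claim follows.

\smallskip
\noindent\emph{Step 5: conclusion.}
Let $l\geq\deg J+1$ and $l'=(l+r)q^{e_1}$.
By~\eqref{eq:small} and Lemma~\ref{lem:skoda}, some $\fj_M$ has a reduction $\fg$ with $JI_N\subset\fg^{l'}$ for $N\gg0$.
For $f\in I_N$ we get
\[
\phi^{e_1}(JS')f=\phi^{e_1}(JS'f^{q^{e_1}})\subset\fg^l.
\]
So $\fc I_N\subset\fj_M^l$.
An extremal valuation has $w(I_N)=0$ by Step 3, hence $w(\fj_M)\leq w(\fc)/l$.
Since $l$ is arbitrary and $\fe\subset\fj_M$ for $M\gg0$, we can combine this with~\eqref{eq:dich}.
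We find that for every $\eta>0$ and $M\gg0$, all extremal valuations satisfy $w(\fj_M)\leq\eta\,w(t)$.

Apply Lemma~\ref{lem:skoda} once more. There are $M$ and $N$ with $tI_N\subset\fj_M^{[q]}$.
For $f\in I_N$ we obtain $f=\phi(t^{-1}\cdot tf^q)\in\fj_M$.
Hence $S$ is generated in degrees at most $\max\{M,N\}$.
\end{proof}

To verify~\eqref{eq:dich}, we first describe admissible algebras by valuations.

\begin{definition}
A discrete valuation $v$ of $\Frac A$ over $k$, with value group $\zz$, is \emph{admissible} if it is invariant under the $k^*$-action given by the grading, $v(t)>0$, and $\phi(t^{-1}\cO_v)\subset\cO_v$.
We call $S$ \emph{valuative} if $A$ is normal and $S=A\cap\bigcap_v\cO_v$ for some set of admissible valuations, possibly infinite.
\end{definition}

An admissible valuation has $v(t)<q$, since otherwise $1=\phi(t^{-1}\cdot t)$ would lie in $\fm_v$.
It is also divisorial (cf.~\cite{DS16}).
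Indeed, finitely many maps $\phi(b\,\cdot\,)$ embed $F_*\cO_v$ in a finite free module, so $F_*\cO_v$ is free of rank $q^{\dim A}$.
Hence the residue field has degree $q^{\dim A-1}$ over its $q$-th powers, and so it has transcendence degree $\dim A-1$.
In particular, $\cO_v$ is essentially of finite type over $k$.

For a compatible prime $P\subset A$, let $S|_P$ be the image of $S$ in $A/P$. It is admissible.
The following Diophantine argument is in the spirit of Shokurov's saturated algebras~\cite{Sho03} and of the work of Datta, Schwede and Tucker on monoid algebras~\cite{DST24}.

\begin{lemma}\label{lem:shilov}
Let $S$ be admissible. For every minimal prime $\fp$ of $tS$, there are a compatible prime $P\subset A$ and an admissible valuation $x$ of $\Frac(A/P)$ such that $\cO_x=(S|_P)_\fp$.
An element of $A$ lies in $S$ if and only if all these valuations $x$ are nonnegative on it.
\end{lemma}

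\begin{proof}
Let $T$ be $S$ or $S_\fp$. For $f\in T[1/t]$ put $\bar v(f)=\sup\{a/b: b\geq1,\ f^b\in t^aT\}$.
This function is ultrametric, and $\bar v(t^jf^n)=j+n\bar v(f)$ for $n\geq1$.
If $\bar v(f)>-1/q$, then $t^{q^{e-1}}f^{q^e}\in T$ for $e\gg0$, so $f\in T$ by~\eqref{eq:gain}.
Hence no positive multiple of $\bar v(f)$ lies in $(-1/q,0)+\zz$.
Therefore $\bar v(f)$ is either $\infty$ or a fraction $a/b$ with $b\leq q$.
In the second case $f^bt^{-a}\in T\setminus\sqrt{tT}$.

Take $T=S_\fp$. Then $f^bt^{-a}$ is a unit.
So $\bar v$ is multiplicative, $T=\{\bar v\geq0\}$, and the elements of finite value are the units of $T[1/t]$.
The ideal $\{\bar v=\infty\}=\bigcap_nt^nT$ is compatible, and the quotient of $T$ by it is a discrete valuation ring.
This defines $P$ and $x$. The valuation is $k^*$-invariant because $\fp$ is homogeneous.

Take $T=S$ and $f\in A\setminus S$. Then $\bar v(f)=a/b<0$, and $f^bt^{-a}$ lies outside some minimal prime of $tS$.
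The corresponding valuation is negative on $f$.
\end{proof}

Apply the lemma to $S|_P$. Let $\Gamma_P$ be the resulting set of valuations, and let $\Gamma_P^\circ\subset\Gamma_P$ consist of those defined on $\Frac(A/P)$ itself.
A valuation in $\Gamma_P$ defined on $\Frac(A/Q)$ comes from a height one prime of $S|_Q$. Hence
\begin{equation}\label{eq:gamma}
\Gamma_P\subset\bigcup_{Q\supset P}\Gamma^\circ_Q.
\end{equation}

The next proposition is the main estimate.
The ring $\Lambda$ in its proof is a variant of Schoutens' cataproducts~\cite{Scho10}. The use of connectedness in Step 5 is modeled on Zariski's theorem that isolated base points are removable~\cite{Zar62}.

\begin{proposition}\label{prop:jets}
Let $S$ be valuative, and assume that $\Gamma_P^\circ$ is finite for every nonzero compatible prime $P$.
Then, for every such $P$, every $x\in\Gamma_P^\circ$, and every $q^{-e}$-linear map $\lambda\colon A\to A/P$,
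\[
\liminf_{m\to\infty}\frac{x(\lambda(S_m))}{m}\geq0.
\]
\end{proposition}

\begin{proof}
We use induction on the height of $P$.
Let $Q\subsetneq P$ be a compatible prime and let $\lambda\colon A\to A/Q$ be $q^{-e}$-linear. Then there is $c\in S\setminus Q$ such that
\begin{equation}\label{eq:ind}
c\,\lambda(S_m)\subset t^{-o(m)}S|_Q.
\end{equation}
For $Q=0$ this holds because $\lambda=\phi^e(b\,\cdot\,)$ for some $b\in\Frac A$.
For $Q\neq0$, take $c$ in all the compatible primes strictly containing $Q$. Then use the induction hypothesis, the finiteness of $\Gamma_Q^\circ$, and Lemma~\ref{lem:shilov}.

Let $\fp\subset S$ be the center of $x$.
Since $\cO_x$ is essentially of finite type, there is a model $S'$ such that $\cO:=S'_{\fp\cap S'}$ surjects onto $\cO_x$. Let $\fP$ be the kernel.
For $f\in\cO[1/t]$ put
\[
\mu_i(f)=\sup\{a\in\zz: f\in t^a\cO+\fP^i[1/t]\}.
\]
For any fixed ideal $\fb\subset\cO$ we have $\cO\cap\fb[1/t]\subset t^{-O(1)}\fb$. This has the following consequence.
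Let $i\leq l$ and $a_0\geq a_1\geq a_2$. If $\mu_i(f)\geq a_0$, $\mu_l(f)\geq a_1$ and $f\in t^{a_2}\cO$, then
\begin{equation}\label{eq:dec}
f\in t^{a_0}\cO+t^{a_1-O(1)}\fP^i+t^{a_2-O(1)}\fP^l,
\end{equation}
with constants depending only on $i$ and $l$.
To see this, choose $f_0\in t^{a_0}\cO$ and $f_1\in t^{a_1}\cO$ congruent to $f$ modulo $\fP^i[1/t]$ and $\fP^l[1/t]$ respectively, and write $f=f_0+(f_1-f_0)+(f-f_1)$.

Define
\[
\alpha=\sup_i\,\limsup_{m\to\infty}\frac{-\mu_i(S_m)}{m}\leq\beta.
\]
A map $\lambda\colon A\to A/P$ extends to $\cO[1/t]$. It kills $\fP^i[1/t]$ for some $i$, and $\lambda(\cO)$ is a finite $\cO_x$-module.
So it is enough to prove that $\alpha\leq0$. Assume that $\alpha>0$.

\smallskip
\noindent\emph{Step 1: a limit ring.}
Let $N_j\to\infty$ be any sequence of positive real numbers.
Fix a nonprincipal ultrafilter. Limits in $j$, the notation $o(N_j)$, and the words ``almost all'' refer to it.
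In the ultrapower of $\cO$, invert the sequences $(t^{a_j})$ with $\lim a_j/N_j=0$.
Then divide by the ideal generated by the sequences $(t^{a_j})$ with $\lim a_j/N_j>0$.
Let $\Lambda$ be the $\fP$-adic completion of the resulting ring. We have
\[
\Lambda/\fP^i\Lambda=\frac{\{(f_j): f_j\in\cO[1/t],\ \lim\mu_i(f_j)/N_j\geq0\}}{\{(f_j):\lim\mu_i(f_j)/N_j>0\}}.
\]
For $i=1$ this is a field, because $\cO/\fP$ is a discrete valuation ring.
As $\fP$ is finitely generated, $\Lambda$ is a complete Noetherian local ring with maximal ideal $\fP\Lambda$.

The relative Frobenius of $\cO\to\Lambda$ is an isomorphism.
Indeed, this holds for the ultrapower because $\cO$ is Noetherian and $F$-finite.
It is preserved by localization, by dividing by an ideal equal to its own Frobenius power, and by $\fP$-adic completion.
Since $t$ is a unit in $\Lambda$, we get
\begin{equation}\label{eq:frob}
F^e_*A\otimes_A\Lambda=F^e_*\Lambda.
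\end{equation}
By Theorem~\ref{thm:known}(5), the map $A\to\Lambda$ is regular. So $\Lambda$ is normal, hence a domain.
By~\eqref{eq:frob}, a $q^{-e}$-linear map $\lambda\colon A\to A/Q$ extends uniquely to $\Lambda\to\Lambda/Q\Lambda$.
The extension is computed term by term on sequences, because $\lambda$ is $\fP$-adically continuous and $\lambda(\cO)$ has bounded powers of $t$ as denominators.

Let $f_j\in S_{m_j}$ with $0<\lim m_j/N_j<\infty$.
By the definition of $\alpha$, the sequence $(t^{\lceil\alpha m_j\rceil}f_j)$ defines an element of $\Lambda$.
For $\rho>0$, let $\fd_\rho\subset\Lambda$ be the ideal generated by all such elements with $\lim m_j/N_j\geq\rho$. Put $\fd=\bigcap_\rho\fd_\rho$.

\smallskip
\noindent\emph{Step 2: we have $\fd\neq0$.}
Let $C$ be the constant of Lemma~\ref{lem:uniform}(2) for $\cO$, and put $i=C+1$.
By Theorem~\ref{thm:known}(4), it is enough to show that no $\fd_\rho$ lies in $\fP^i\Lambda$.
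If one does, there are $\eta>0$ and infinitely many $m$ such that
\[
\mu_i(S_n)\geq(-\alpha+i\eta)m\qquad\text{for }m\leq n\leq m+D.
\]
Shrinking $\eta$, we may assume that $l_0=(\beta-\alpha)/\eta$ is an integer. Put $l=l_0+i$.
For the same $n$ we have $\mu_l(S_n)\geq-\alpha m-o(m)$ and $S_n\subset t^{-\beta n}\cO$.
So~\eqref{eq:dec} gives $t^aS_n\subset\fb^l$, where $\fb=t^{\lfloor\eta m\rfloor}\cO+\fP$ and $a=\beta m+o(m)$. We may take $a\geq\beta(m+1)$.

Fix one such $m$. By Lemma~\ref{lem:uniform}(2) and Theorem~\ref{thm:known}(2), for all $n\gg0$ we have
\[
t^{\lceil an/m\rceil}S_n\subset\fb^{\lfloor(l_0+1)n/m\rfloor-O(1)}.
\]
Hence $\alpha\leq(a-(l_0+1)\lfloor\eta m\rfloor)/m$.
As $m\to\infty$, the right-hand side tends to $\alpha-\eta$. This is a contradiction.

\smallskip
\noindent\emph{Step 3: we have $\fP\Lambda\subset\fd$.}
By~\eqref{eq:frob}, the $\Lambda$-module $F^e_*\Lambda$ is generated by homogeneous elements of $S$.
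So the sequences that generate $\fd_\rho$ also generate the $\Lambda$-module $F^e_*\fd_\rho$.
Applying $\phi$ to them gives $\phi(\fd_{q\rho})\subset\fd_\rho$.
Thus $\fd$ is compatible, and in particular radical.

Let $\fQ$ be a minimal prime of $\fd$. Then $Q=\fQ\cap A$ is a compatible prime contained in $P$. It is enough to show that $Q=P$, so assume otherwise.
Let $\lambda\colon A\to A/Q$ be $q^{-e}$-linear, and let $c$ be as in~\eqref{eq:ind}.
The homogeneous components of $c\lambda(S_m)$ have degree $m/q^e+O(1)$, and the factors $t^{o(N_j)}$ are units in $\Lambda$.
Therefore~\eqref{eq:ind} gives $c\lambda(\fd_{q^e\rho})\subset\fd_\rho$ modulo $Q\Lambda$.
By Theorem~\ref{thm:known}(4), $c\lambda(\fd)\subset\fd$ modulo $Q\Lambda$. As $c\notin\fQ$, we get $\lambda(\fd)\subset\fQ/Q\Lambda$.

The maps $\lambda$ span the dual of $F^e_*A\otimes_A\kappa(Q)$. So $F^e_*\fd$ maps to zero in
\[
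F^e_*A\otimes_A\kappa(\fQ)=F^e_*\bigl(\Lambda_\fQ/\fQ^{[q^e]}\Lambda_\fQ\bigr)
\]
for every $e$. Hence $\fd\Lambda_\fQ=0$. Since $\Lambda$ is a domain, this contradicts Step 2.

\smallskip
\noindent\emph{Step 4: for every sufficiently large real number $N$, there is a finite set $\Sigma\subset S$ such that no valuation $w$ on $\cO[\Sigma]$ has $w(\fP)=Nw(t)>0$.}
Otherwise, run Steps 1--3 with a sequence $N_j\to\infty$ of exceptions.
Fix $\rho>2/\alpha$. Choose finitely many generators $(g_{lj})_j$ of $\fd_\rho$ of the form described in Step 1.
There is an integer $M\geq0$ such that, for almost all $j$,
\[
g_{lj}\in t^{\lceil2N_j\rceil}S\cap t^{-\lfloor MN_j\rfloor}\cO.
\]
Let $y$ belong to a fixed finite set of generators of $\fP$.
By Step 3, there are $u_{lj}\in t^{-o(N_j)}\cO$ and $0<\eta<1$ such that $h_j=y-\sum_lu_{lj}g_{lj}$ satisfies $\mu_{M+2}(h_j)\geq\eta N_j$ for almost all $j$.
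Since $y\in\fP$ and $S$ maps into $\cO_x$, we also have $\mu_1(h_j)\geq2N_j-o(N_j)$. By~\eqref{eq:dec},
\[
h_j\in t^{2N_j-o(N_j)}\cO+t^{\eta N_j-o(N_j)}\fP+t^{-MN_j-o(N_j)}\fP^{M+2}.
\]
Let $\Sigma_j$ consist of the elements $t^{-\lceil2N_j\rceil}g_{lj}$.
As $N_j$ is an exception, there is a valuation $w_j$ on $\cO[\Sigma_j]$ with $w_j(t)=1$ and $w_j(\fP)=N_j$.
The formulas above give $w_j(y)\geq(1+\eta)N_j-o(N_j)$.
So for almost all $j$, every generator $y$ has $w_j(y)>N_j$. This is a contradiction.

\smallskip
\noindent\emph{Step 5: we have $\fP\subset t^NS_\fp$ for every large integer $N$.}
Take $\Sigma$ as in Step 4. The normalization of $S'[\Sigma]$ lies in $S$; let $\cO'$ be its localization at $\fp$.
Let $W$ be the normalized blow-up of the ideal $t^N\cO'+\fP\cO'$.
It is covered by the open set $W_1$ where $t^N$ generates this ideal and the open set $W_2$ where $\fP$ does.
By Step 4, $W_1\cap W_2$ misses the closed fiber.
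This fiber is connected by Zariski's main theorem. So it lies in $W_1$ or in $W_2$, and by properness $W=W_1$ or $W=W_2$.
If $W=W_2$, then $t^N$ is integral over $\fP\cO'$. This is impossible, since $\cO'\to\cO_x$ kills $\fP$ but not $t$.
Hence $W=W_1$ and $\fP\subset t^N\cO'$.

\smallskip
\noindent\emph{Step 6: the contradiction.}
Put $P'=P\cap S'$. Choose $H_0\in S'\setminus\fp$ and $C'\geq0$ such that $T=S'[1/H_0]$ and $\bar T=T/P'T$ have the following properties:
\begin{itemize}
\item $\phi(T)\subset T+t^{-C'}P'T$;
\item the center of $x$ on $\bar T$ is a principal ideal $(\varpi)=\sqrt{t\bar T}$, and both $\bar T$ and $\bar T/(\varpi)$ are regular;
\item on $\bar T$ we have $\phi=\Phi(\varpi^b\,\cdot\,)$, where $\Phi$ generates $\operatorname{Hom}(F_*\bar T,\bar T)$ over $F_*\bar T$.
\end{itemize}
This is possible because these properties hold after localizing at $\fp$. Since $\phi(1)=1$, we have $b\leq q-1$.

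Take a large integer $N>C'$. By Step 5, there is $H\in H_0S\setminus\fp$ with $HP'\subset t^NS$.
We have $H^q\notin tS$. As $S$ is valuative, some admissible valuation $v$, nonnegative on $S$, satisfies $qv(H)<v(t)<q$.
Thus $v(H)=0$. So $v$ is nonnegative on $T$, and $v(P')\geq Nv(t)$.
Its center defines a prime $\fq\subset\bar T$ containing $\varpi$.

Suppose that $\fq\neq(\varpi)$. Choose $h\in T$ such that $\varpi,h$ are part of a regular system of parameters of $\bar T_\fq$.
Then $\varpi^bh^{q-1}\notin\fq^{[q]}\bar T_\fq$. So there is $f\in T$ such that the image of $\phi(fh^{q-1})$ in $\bar T$ is not in $\fq$.
As $N>C'$, this gives $v(\phi(fh^{q-1}))=0$.
On the other hand $fh^{q-1}\in t^{-1}\fm_v^q$, so $\phi(fh^{q-1})\in\fm_v$. This is absurd.

Hence $\fq=(\varpi)$, and $v$ is nonnegative on $\cO$.
Since $P\neq0$, the number $v(\fP)/v(t)$ is finite, and it is at least $N$. This contradicts Step 4.
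\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebra}]
With $\phi=\psi(t\,\cdot\,)$ the algebra $S$ is admissible.
It is valuative, by means of the height one primes containing $t$.
We prove that every valuative algebra is finitely generated, by induction on $\dim A$.

First we check that $\Gamma_P^\circ$ is finite for every nonzero compatible prime $P$. Put
\[
S^+=(A/P)^\nu\cap\bigcap_{x\in\Gamma_P^\circ}\cO_x.
\]
Choose a nonzero homogeneous $c\in S|_P$ lying in the conductor of $A/P$ and in all its nonzero compatible primes.
By Lemma~\ref{lem:shilov}, $cS^+\subset S|_P$.
So for $f\in S^+_m$ and all $n$, the element $t^{\beta\deg c}c\,(t^{\beta m}f)^n$ lies in the image of $S'$.
Thus $t^{\beta m}f$ lies in the normalization of this image, which is therefore a model of $S^+$.
Hence $S^+$ is valuative, and it is finitely generated by induction.
Each $\cO_x$ is a localization of $S|_P$, hence of $S^+$, at a height one prime containing $t$. There are finitely many such primes in $S^+$.

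Now Proposition~\ref{prop:jets} applies. Together with~\eqref{eq:gamma} and Lemma~\ref{lem:shilov}, it gives
\begin{equation}\label{eq:thick}
\lambda(S_m)\subset t^{-o(m)}S|_Q
\end{equation}
for every nonzero compatible prime $Q$ and every $q^{-e}$-linear map $\lambda\colon A\to A/Q$.

We show by descending induction on $P$ that $S|_P$ is finitely generated for every compatible prime $P$. The case $P=0$ is the theorem.
By induction, we can choose a model $S'$ of $S$ that surjects onto $S|_Q$ for every compatible prime $Q\supsetneq P$.
Let $S'$ be generated in degrees at most $M_0\geq1$, and let $\fe$ be its ideal of elements of positive degree.
Let $C$ be the constant of Lemma~\ref{lem:uniform}(2) for $S'$.

Fix $Q\supsetneq P$ and $l>C$, and put $Q'=Q\cap S'$.
By Theorem~\ref{thm:known}(3), for $e\gg0$ the $Q'$-primary component $\fq$ of $(Q')^{[q^e]}$ is contained in $Q^l$.
The $S|_Q$-module $F^e_*(S'/\fq)$ is finite and torsion-free, so it embeds in a finite free module. The $t$-power torsion of the cokernel is killed by a fixed power of $t$.
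Applying~\eqref{eq:thick} to the components of the embedding gives
\[
S_n\subset t^{-o(n)}S'_n+Q^l.
\]
Recall that $t^{\beta n}S_n\subset S'$, that $S'_n\subset\fe^{\lfloor n/M_0\rfloor}$, and that $S'\cap Q^l\subset t^{-O(1)}(Q')^l$.
So for $m\gg0$ and $m\leq n\leq m+D$ we obtain
\[
t^aS_n\subset\fb^l,\qquad\fb=t^{a_1}\fe^{a_2}+Q',
\]
where $\beta(m+1)\leq a=\beta m+O(1)$, $la_1=\beta m-o(m)$, and $la_2=m/M_0-O(1)$.
By Lemma~\ref{lem:uniform}(2), every extremal semivaluation $w$ on $S$ satisfies
\[
a\,w(t)\geq(l-C)\min\{a_1w(t)+a_2w(\fe),\,w(Q')\}.
\]
Given $\eta>0$, choose $l$ large and then $m$ large. The inequality then gives $w(\fe)\leq\eta\,w(t)$ or $w(Q')\leq a\,w(t)$.

Extremal valuations on $S|_P$ are extremal semivaluations on $S$.
The product of the ideals $Q'$, over all $Q\supsetneq P$, maps into the smallest nonzero compatible ideal of $A/P$.
So~\eqref{eq:dich} holds for $S|_P$, with the ideals generated by $\fe$ and by this product.
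By Proposition~\ref{prop:criterion}, $S|_P$ is finitely generated.
\end{proof}

\section{Proof of the main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:rees}]
The condition is necessary, because $\cR(\cV_1)$ is a quotient of $\cR(\cV)$.
The converse is local. So we assume that $X=\Spec R$ and discard the valuations that have no center on $X$.

We begin with $S=\cR(\cV_1)\subset R[z]$, graded by total degree.
It is the intersection of $R[z]$ with finitely many discrete valuation rings, so it is a Krull domain.
The locus $Z\subset X$ where $S$ is not finitely generated is closed.
Indeed, suppose that $S\otimes R_\fq$ is finitely generated, and choose $0\neq g\in R$ with $S[1/g]=R[1/g][z]$.
Take a normal finitely generated $R$-subalgebra $S'\subset S$ that agrees with $S$ over $R_\fq$ and over $R[1/g]$.
Only finitely many height one localizations of $S'$ fail to contain $S$, and each of the corresponding primes meets $R\setminus\fq$.
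So $S'=S$ over a neighborhood of $\fq$.

Let $\fb$ be the ideal of $Z$ in the local ring of a closed point of $Z$.
The sum of the ideals $\psi(\fb)$, over all maps $\psi$ with $\Delta_\psi\geq B$, contains $\fb$ and is preserved by all these maps.
Its minimal primes would be centers of $F$-purity contained in $Z$. So it is the unit ideal.
After shrinking $X$, we find $t$ vanishing on $Z$ and a map $\psi$ with $\Delta_\psi\geq B$ and $\psi(t)=1$.
By~\eqref{eq:disc}, the extension of $\psi$ to $R[z]$ preserves $S$.

The ring $S[1/t]$ is finitely generated. Choose a normal finitely generated graded $R$-subalgebra $S'\subset S$ with $S'[1/t]=S[1/t]$.
The valuations of the finitely many height one primes of $S'$ containing $t$ are nonnegative on $R$.
Since $S\subset R[z]$, we get $t^{\beta m}S_m\subset S'$ for some $\beta$.
By Theorem~\ref{thm:algebra}, $\cR(\cV_1)$ is finitely generated.

We add the other valuations one at a time. Let $\phi$ be a splitting of $R$ with $\Delta_\phi\geq B$.
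Suppose that $R'=\cR(\cV')$ is finitely generated, where $\cV_1\subset\cV'\subset\cV$, and let $v\in\cV\setminus\cV'$.
The ring $R'$ is normal, and $\phi$ extends to a splitting of it.
Let $t$ be a new variable. Extend $v$ monomially to $R'[t]$, with $v(z_i)=0$ and $v(t)=1$. Consider
\[
S=\bigoplus_{m\geq0}\{f\in R'[t]: v(f)\geq m\}\,y^m\subset R'[t,y].
\]
This is a Krull domain, and $t^mS_m\subset R'[t,ty]$.
Since $a_v(X,\Delta_\phi)<1$, \eqref{eq:disc} shows that $v(f)\geq qm-1$ implies $v(\phi(f))\geq m$.
Also $\phi(t^{-1}R'[t])\subset R'[t]$.
Hence $\psi=\phi(t^{-1}\,\cdot\,)$ preserves $S$, and $\psi(t)=1$.
By Theorem~\ref{thm:algebra}, $S$ is finitely generated.
Setting $t=0$ maps $S$ onto $\cR(\cV'\cup\{v\})$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extraction} and Corollary~\ref{cor:closed}]
By Theorem~\ref{thm:rees}, $\cR(\cV)$ is finitely generated.
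As in~\cite{Mor20}, we extract the valuations $v_1,\dots,v_s$ in turn.

Let $\fa_m$ be the valuation ideals of $v_1$, and choose $d$ with $\fa_{dn}=\fa_d^n$ for all $n$.
The blow-up $X_1\to X$ of $\fa_d$ is normal, and it is an isomorphism away from the center of $v_1$.
The reduced preimage of this center is $\Proj\bigoplus_n\fa_{dn}/\fa_{dn+1}$, which is integral.
So $\fa_d\cO_{X_1}=\cO_{X_1}(-bE_1)$ for a prime divisor $E_1$ and an integer $b>0$.
For $n\gg0$ we have $\fa_{dn}=\{\operatorname{ord}_{E_1}\geq bn\}$, hence $\operatorname{ord}_{E_1}=v_1$.
Thus $E_1$ is the exceptional locus, it is $\qq$-Cartier, and $-E_1$ is ample over $X$.

The Rees algebra of $v_2,\dots,v_s$ on $X_1$ is finitely generated.
To check this, consider the chart given by a local section $f$ of $\fa_d$, and discard the valuations with no center on it.
Localize $\cR(\cV)$ at $fz_1^d\prod_{i\geq2}z_i^{v_i(f)}$.
The algebra in question is the part of this localization with degrees in $\{0\}\times\nn^{s-1}$. It is finitely generated by Gordan's lemma.

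Repeating the construction, we get $\pi\colon Y=X_s\to\dots\to X_1\to X$.
At each step, the strict transform of an earlier exceptional divisor differs from its pull-back by a multiple of the new one. So it stays $\qq$-Cartier.
Let $G$ be a positive combination of the pull-backs of $E_1,\dots,E_s$, with rapidly decreasing coefficients.
Then $-G$ is ample over $X$, and the support of $G$ is $\Ex(\pi)$. This proves (1)--(4).

Conversely, suppose that $\cV$ has one element and that (1)--(4) hold, with exceptional divisor $E$.
Then $\cR(\cV)=\bigoplus_m\pi_*\cO_Y(-mE)$ is finitely generated. This finishes the proof of Corollary~\ref{cor:closed}.

Finally, assume that all the log discrepancies are less than one, and write $K_Y+\Delta_Y=\pi^*(K_X+B)$.
Then $\Delta_Y$ is effective, with positive coefficients along $\Ex(\pi)$.
If $\phi$ is a local splitting of $X$ with $\Delta_\phi\geq B$, then its divisor on $Y$ is at least $\Delta_Y$. So $(Y,\Delta_Y)$ is sharply $F$-pure.
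Put $B_Y=\Delta_Y-\epsilon G$ for a small rational number $\epsilon>0$. Then (5)--(7) hold.
Statement (8) holds because $(Y,B_Y+\epsilon G)$ is log canonical.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Every such model equals $\Proj\bigoplus_n\fa_{n\mathbf m}$ for some $\mathbf m\in\nn^s$.
We may assume that $X$ is affine. Fix finitely many homogeneous generators of $\cR(\cV)$.
Consider the monomials in these generators whose degree is a positive multiple of $\mathbf m$.
The model is covered by the spectra of the degree zero parts of the localizations at these monomials.
Each such chart depends only on which generators occur in the monomial. So there are finitely many possibilities.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cone}]
Let $\fa_m$ be the valuation ideals of $v$.
By Theorem~\ref{thm:rees}, the algebra $\bigoplus_{m\in\zz}\fa_mt^{-m}$ is finitely generated.
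Its spectrum is flat over $\Spec k[t]$, with general fiber $X$ and special fiber $\Spec\gr_vR$.
Near the center of $v$, choose a splitting $\phi$ with $\Delta_\phi\geq B$. Then $a_v(X,\Delta_\phi)=0$.
By~\eqref{eq:disc}, we have $\phi(\fa_{qm})\subset\fa_m$ and $\phi(\fa_{qm+1})\subset\fa_{m+1}$.
So $\phi$ induces a graded splitting of $\gr_vR$, and hence a global splitting of $\Proj\gr_vR$.
We saw above that this $\Proj$ is the exceptional divisor of the extraction of $v$.
\end{proof}

We end by showing that the condition in Corollary~\ref{cor:closed} can fail. The construction is Zariski's~\cite{Zar62}.

\begin{example}\label{ex:endpoint}
Assume that $k\neq\overline{\mathbb F}_p$. Let $X$ be the affine cone over an ordinary smooth plane cubic $C$. Then $(X,0)$ is sharply $F$-pure.
Choose a point $c\in C$ such that $\cO_C(3c)\otimes\cO_C(-1)$ is not torsion.
Blow up the vertex, and then the point $c$ of the exceptional curve.
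We get a surface $W$ with exceptional curves $C$ and $E$, where $C^2=-4$ and $E$ has log discrepancy one.

Suppose that $Y\to X$ extracts only $E$, and that $E$ is $\qq$-Cartier on $Y$.
Then $W\to Y$ is a morphism contracting $C$, and the pull-back of $4E$ is $4E+C$.
Its restriction to $C$ must be torsion. But this restriction is $\cO_C(3c)\otimes\cO_C(-1)$, a contradiction.
\end{example}

\end{document}
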